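# Langevin recombination as the mean-field limit of annihilating screw dislocations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the many-particle limit of positive and negative screw dislocations in the plane that interact through the unregularized Coulomb force, are subject to thermal noise, and annihilate on collision. The result is global in time, and the diffusivity may vanish at any rate slower than $1/N$. The limit is not the signed-density equation that had been expected. The two species interpenetrate and annihilate at the rate $2\rho^+\rho^-$, which is Langevin's recombination law.

## 1. Introduction

Blass, Fonseca, Leoni and Morandotti [3] constructed the motion of finitely many screw dislocations up to the first collision. Collision times were later estimated in [15]. For plasticity one needs to continue past collisions, where dislocations of opposite sign annihilate, and to find the equation for the densities as the number of dislocations tends to infinity.

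We solve this problem in the plane, for isotropic mobility and with thermal noise. Let $K(x)=x/(2\pi|x|^2)$, so that $\operatorname{div}K=\delta_0$, and fix an applied force $f\in\mathbb R^2$, possibly zero. Particles with signs $b_i=\pm1$ move by
$$
dX_i=v_i\,dt+\sqrt{2D_N}\,dB_i,\qquad v_i=b_i\Big(f+\frac1N\sum_{j\ne i}b_jK(X_i-X_j)\Big),\tag{1}
$$
where the $B_i$ are independent Brownian motions. Two particles of opposite sign are removed when they meet, and sums run over the survivors.

### Previous results

* For one species, the mean-field limit is known [6, 25], also for attractive forces [23].
* For two signs without annihilation, the limit is the conservative Groma–Balogh system [11] or its viscous version. This was proved for regularized forces in [10]. For the singular force it was proved in [21], along subsequences and for a fixed, sufficiently large diffusivity.
* With annihilation, limits for dislocations were known only in one dimension [19, 20].
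* Reaction terms have been derived for Brownian particles that exert no forces and react at a range tuned with $N$ [14, 26].

Van Meurs and Tardy [22] recently proved that (1), with $f=0$, is well posed. Its mean-field limit is raised as an open problem in [21] and [22]. The candidate they point to is the Chapman–Rubinstein–Schatzman–E model [4, 7], studied in [1, 18]. With diffusion included, it reads
$$
\partial_tq+\operatorname{div}(|q|E)=D\Delta q,\qquad E=f+K*q.\tag{2}
$$
Here $q$ is the signed density, and opposite signs cancel as soon as they overlap. The one-dimensional limit in [20] is of this type.

### The new result

Let $\rho_0^\pm\ge0$ be bounded and compactly supported, with masses $m^\pm>0$. Start with $N^\pm$ particles of sign $\pm$, where $N^\pm/N\to m^\pm$, placed independently with densities $\rho_0^\pm/m^\pm$. If the annihilations occur at times $t_k$ and places $y_k$, put
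$$
\mu_N^\pm(t)=\frac1N\sum_{i\text{ alive},\ b_i=\pm1}\delta_{X_i(t)},\qquad a_N=\frac1N\sum_{t_k\le T}\delta_{(t_k,y_k)}.
$$
The limit equation is
$$
\partial_t\rho^\pm\pm\operatorname{div}(\rho^\pm E)=D\Delta\rho^\pm-2\rho^+\rho^-,\qquad E=f+K*(\rho^+-\rho^-).\tag{3}
$$
A *weak solution* is a pair of narrowly continuous curves of finite nonnegative measures, with densities in $L^2((0,T)\times\mathbb R^2)$, that satisfies (3) in distributions. For such a pair, $E\in L^2+L^\infty$ and $\nabla E\in L^2$.

**Theorem 1.** *Assume that*
$$D_N\to D\in[0,\infty),\qquad ND_N\to\infty.$$
*If $D=0$, assume also that $\rho_0^\pm$ are Lipschitz. Then for every $T>0$, equation (3) has a unique weak solution with data $\rho_0^\pm$, and*
$$
\sup_{t\le T}d_{BL}\big(\mu_N^\pm(t),\rho^\pm(t)\big)\to0,\qquad d_{BL}\big(a_N,\,2\rho^+\rho^-\,dt\,dx\big)\to0
$$
*in probability, where $d_{BL}$ is the bounded Lipschitz distance.*

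The coefficient $2$ is the sum of the two mobilities. This is the law that Langevin [16] proposed for ions in 1903.

**Corollary 2.** *In the setting of Theorem 1, suppose that $\rho_0^+\rho_0^-=0$. If $\int_0^T\!\int\rho^+\rho^->0$, then $q=\rho^+-\rho^-$ does not solve (2) on $[0,T]$. This happens for every $T$ if $D>0$. It happens for all large $T$ if $D=0$, $f=0$ and $m^+=m^-$.*

The small parameter in the proof is the coupling constant
$$\Gamma=\frac1{2\pi ND_N}\to0.$$
The parameter $\gamma$ of [22] equals $\Gamma/2$. Theorem 1 therefore covers the usual scaling $\gamma=\tilde\gamma/N$ for every $\tilde\gamma>0$. It also covers the whole range $1/N\ll\gamma\ll1$, in which the limit has no diffusion. We do not identify the limit when $ND_N$ stays bounded, although Remark 8 gives partial information. Nor do we treat the finite set of glide directions of [3].

### Idea of the proof

Away from collisions, the drift in (1) is divergence free. We record the time and place of every annihilation and prove an entropy inequality for this record (Section 2).

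The Fisher information in that inequality has a part that is invisible macroscopically, carried by close pairs of *equal* sign. We show that this part is at least $\iint(\rho^+)^2+(\rho^-)^2$ (Sections 3–5). The macroscopic chain rule for the entropy produces only $\iint(\rho^+-\rho^-)^2$. The difference, $2\iint\rho^+\rho^-$, is exactly what forces the annihilation rate to be $2\rho^+\rho^-$ (Section 6).

Several general ideas are borrowed. The use of entropy and Fisher information for singular particle systems follows [9], and the one-block argument follows [12]. Smearing charges at nearest-neighbour scale is used in [17]. Combining lower semicontinuity with a chain rule is the scheme of [24], applied to a collision process in [8].

## 2. The entropy inequality

Write $\Phi(z)=z\log z$ and $I(F)=4\int|\nabla\sqrt F|^2$. In Sections 2.1 and 2.2, constants may depend on $N$.

### 2.1. Up to the next collision

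Consider $n$ particles, and let $\Omega\subset\mathbb R^{2n}$ be the set of configurations with distinct positions. On $\Omega$,
$$
\operatorname{div}v=0,\qquad X\cdot v=f\cdot\sum_ib_ix_i+\frac1{2\pi N}\sum_{i<j}b_ib_j.\tag{4}
$$

**Lemma 3.** *Start (1) at time $t_0$ with a density $F_{t_0}\le C_0e^{-\alpha|X|}$, not necessarily normalized. Let $\zeta$ be the lifetime in $\Omega$, and let $F_t$ be the density of $X(t)$ on $\{t<\zeta\}$. With $C$ independent of $C_0$ and $t_0$, the following hold on $[t_0,T]$.*

*(a) $F_t\le CC_0e^{-\alpha|X|}$. If $i\neq j$ and $b_i=b_j$, then $\iint F_t|x_i-x_j|^{-2}\,dX\,dt\le CC_0$.*

*(b) Almost surely on $\{\zeta\le T\}$, the limit $X(\zeta-)$ exists and exactly one pair of particles coincides in it. The two have opposite signs. On the event that this pair is $\{i,j\}$, the time, the collision point $y$ and the other positions $X'$ have law $\frac2N\gamma_{ij}\,dt\,dy\,dX'$, where $\gamma_{ij}\le CC_0e^{-\alpha|(y,X')|}$.*

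*(c) Summing over pairs of opposite sign,*
$$
\int\Phi(F_T)+\frac2N\sum_{\{i,j\}}\int\Phi(\gamma_{ij})\,dt\,dy\,dX'+D_N\int_{t_0}^TI(F_t)\,dt\le\int\Phi(F_{t_0}).
$$

*Proof.* (a) Put $w=\exp(-\alpha\sqrt{1+|X|^2})$. By (4), $|v\cdot\nabla w|+|\Delta w|\le Cw$. The density $F$ is the increasing limit of the solutions of
$$\partial_tF+v\cdot\nabla F=D_N\Delta F$$
with zero boundary values on bounded smooth domains exhausting $\Omega$. The maximum principle gives the first bound. Moreover, $F$ is smooth in $\Omega$ for $t>t_0$, and $F_t\to F_{t_0}$ in $L^1$ as $t\downarrow t_0$.

The functions $|K(x_i-x_j)|$ are integrable against $\sqrt w$. So are products of two of them belonging to different pairs. Hence $\mathbb E\int_{t_0}^{\zeta\wedge T}|v|\,dt<\infty$, and on $\{\zeta\le T\}$ the limit $X(\zeta-)$ exists and lies outside $\Omega$.

Let $b_i=b_j$ and $u=x_i-x_j$. The drift of the nonnegative process $\log(1+|u|^{-2})$ is
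$$-\frac{2}{\pi N|u|^2(1+|u|^2)}$$
plus a function integrable against $w$. Itô's formula, localization and Fatou's lemma give the second bound in (a). They also show that this process is finite at $(\zeta\wedge T)-$, so particles of equal sign do not collide.

(b) Let $\theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\varepsilon$ set
$$\theta_\varepsilon(u)=\theta\Big(\frac{\log|u|}{\log\varepsilon}\Big),\qquad\kappa_\varepsilon=-K\cdot\nabla\theta_\varepsilon .$$
Then $\|\nabla\theta_\varepsilon\|_2+\|\Delta\theta_\varepsilon\|_1\to0$. The function $\kappa_\varepsilon$ is a probability density supported in $\{|u|\le\varepsilon\}$, and $\kappa_\varepsilon\le C|u|^{-2}/|\log\varepsilon|$. Let a superscript $ij$ denote evaluation at $x_i-x_j$. Then
$$
v\cdot\nabla\theta^{ij}_\varepsilon=-\frac2Nb_ib_j\kappa_\varepsilon^{ij}+o(1),\tag{5}
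$$
where in this proof $o(1)$ is meant in $L^1(\sqrt w\,dX)$.

Let $b_i\ne b_j$, and apply Itô's formula to $\psi\theta_\varepsilon^{ij}$ with $\psi(t,X)\in C_c^\infty$. By (5),
$$
\mathbb E\big[\psi(\zeta,X(\zeta-));\ \zeta\le T,\ X_i(\zeta-)=X_j(\zeta-)\big]=\lim_{\varepsilon\to0}\frac2N\iint\psi F\kappa_\varepsilon^{ij}.
$$
The functions
$$\gamma_{ij}^\varepsilon(t,y,X')=\int F_t(x_i=y+u,\,x_j=y,\,X')\,\kappa_\varepsilon(u)\,du$$
satisfy the bound claimed for $\gamma_{ij}$. They therefore converge weakly to a function $\gamma_{ij}$ with the stated properties. Since this exit law is absolutely continuous in $(y,X')$, no other pair coincides at the same time.

(c) Multiply
$$\partial_t\Phi(F)+v\cdot\nabla\Phi(F)=D_N\Delta\Phi(F)-4D_N|\nabla\sqrt F|^2$$
by $\varphi_\varepsilon=\prod_{i<j}(1-\theta^{ij}_\varepsilon)$ and integrate. We have $|\Phi(F)|\le C\sqrt w$ and
$$\Delta\varphi_\varepsilon=o(1),\qquad v\cdot\nabla\varphi_\varepsilon=\frac2N\sum_{i<j}b_ib_j\kappa_\varepsilon^{ij}+o(1).$$
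For equal signs, $\iint\Phi(F)\kappa^{ij}_\varepsilon\le C\iint F\kappa_\varepsilon^{ij}\to0$ by (a). For opposite signs, Jensen's inequality and weak lower semicontinuity give
$$\liminf_{\varepsilon\to0}\iint\Phi(F)\kappa_\varepsilon^{ij}\ge\liminf_{\varepsilon\to0}\int\Phi(\gamma^\varepsilon_{ij})\ge\int\Phi(\gamma_{ij}).$$
Letting $\varepsilon\to0$ proves (c), with the Fisher information computed on $\Omega$. Since $\Omega^c$ is a finite union of subspaces of codimension two, $H^1(\Omega)=H^1(\mathbb R^{2n})$. ∎

### 2.2. The record

Iterating Lemma 3 defines the process for all times. Its *record* at time $t$ consists of the positions $X$ of the survivors and the history $h$, which lists the labels, times and places of the annihilations so far. Let $\mathfrak m_t$ be the measure that gives each sequence of $k$ disjoint opposite-sign pairs the weight
$$(2/N)^k\,dt_1\,dy_1\cdots dt_k\,dy_k\,dX,\qquad 0<t_1<\dots<t_k<t.$$

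By Lemma 3 and the strong Markov property, the record has a density $p_t(h,X)$ with respect to $\mathfrak m_t$. This density is bounded and decays exponentially in $(y_1,\dots,y_k,X)$. For fixed $h$, it is the function $F_t$ of Lemma 3, started at time $t_k$ from the function $\gamma_{ij}(t_k,y_k,\cdot)$ of the preceding stage. Write
$$
\langle\!\langle G\rangle\!\rangle=\mathbb E\int_0^TG\,dt,\qquad\sigma_i=\nabla_{x_i}\log p_t,\qquad\mathcal I=\Big\langle\!\!\Big\langle\sum_i|\sigma_i|^2\Big\rangle\!\!\Big\rangle .
$$
Integrate Lemma 3(c) over histories and sum over $k$. The terms containing $\gamma_{ij}$ telescope, leaving
$$
\mathbb E\log p_T+D_N\mathcal I\le\mathbb E\log p_0.\tag{6}
$$
Lemma 3(a) gives
$$
\Big\langle\!\!\Big\langle\sum_{i\ne j,\ b_i=b_j}|x_i-x_j|^{-2}\Big\rangle\!\!\Big\rangle<\infty.\tag{7}
$$

Suppose that $W\ge0$ is, for each set of survivors, a bounded Lipschitz function of their positions, and that $W$ does not increase when particles are removed. Then
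$$
-\Big\langle\!\!\Big\langle\sum_i(v_i-D_N\sigma_i)\cdot\nabla_iW\Big\rangle\!\!\Big\rangle\le\mathbb EW(X(0)).\tag{8}
$$
To see this, apply Itô's formula on each stage to a mollification of $W$, and integrate the Laplacian by parts. The mollification can be removed because $p|v|$ and $|\nabla_X p|$ are integrable. Summing over the stages gives (8).

### 2.3. A bound uniform in $N$

From now on, constants are independent of $N$, and $N$ is large. Freeze each removed particle at its collision point. By (4), Itô's formula and Gronwall's lemma,
$$
\mathbb E\sup_{t\le T}\frac1N\sum_{\text{all }i}|X_i(t)|^2\le C.\tag{9}
$$

For a finite measure $\rho$ with finite first moment, on $\mathbb R^2$ or on $[0,T]\times\mathbb R^2$, let $H(\rho)=\int(\rho\log\rho-\rho)$. Set $H(\rho)=\infty$ if $\rho$ has no density. Put $H_0=H(\rho_0^+)+H(\rho_0^-)$.

Consider triples $\tau=(\varphi^+(x),\varphi^-(x),\psi(t,x))$ in which each function equals $-|x|$ plus a continuous compactly supported function. Define
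$$
\Lambda_\tau(\mu^+,\mu^-,a)=\sum_\pm\Big(\int\varphi^\pm d\mu^\pm-\int e^{\varphi^\pm}\Big)+\int\psi\,da-2\iint e^\psi .
$$
By convex duality, the supremum of $\Lambda_\tau$ over a suitable countable set of triples is $H(\mu^+)+H(\mu^-)+2H(a/2)$.

There are $N^+!N^-!/(n^+!n^-!)$ sequences of $k$ disjoint pairs, where $n^\pm=N^\pm-k$. With $c_N=N^+!N^-!/N^{N^++N^-}$, it follows that
$$
\int e^{N(\sum_\pm\int\varphi^\pm d\mu_N^\pm(T)+\int\psi\,da_N)}d\mathfrak m_T
=c_N\sum_k\frac{(2N\iint e^\psi)^k}{k!}\prod_\pm\frac{(N\int e^{\varphi^\pm})^{n^\pm}}{n^\pm!}.
$$
Hence $\int e^{N\Lambda_\tau}d\mathfrak m_T\le c_N$.

Jensen's inequality gives $\mathbb EG\le\mathbb E\log p_T+\log\int e^Gd\mathfrak m_T$ for a function $G$ of the record. Stirling's formula gives $(\mathbb E\log p_0+\log c_N)/N\to H_0$. So (6) implies, for each finite set of triples,
$$
\mathbb E\max_\tau\Lambda_\tau\big(\mu_N^+(T),\mu_N^-(T),a_N\big)+\frac{D_N}N\mathcal I\le H_0+o(1).\tag{10}
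$$
Note that $D_N/N=1/(2\pi\Gamma N^2)$. Taking a single triple and using (9), we obtain
$$
\mathcal I\le C\Gamma N^2.\tag{11}
$$

## 3. Three estimates on nearest neighbours

Fix $r>0$ and a configuration of distinct particles. Let $d_k(i)$ be the distance from $x_i$ to its $k$-th nearest neighbour, capped at $r$. It equals $r$ if there is no such neighbour. Let $s_i\le R_i$ be the corresponding first and second distances among particles of the same sign as $i$. Put
$$
P=\sum_i\frac1{d_1(i)d_2(i)},\qquad Q=\sum_i\frac1{R_i^2}.
$$
Constants in this section do not depend on $r$ or on the number of particles.

We repeatedly use *bounded overlap*: a point $x$ lies in at most $7k+1$ of the closed discs $\bar B(x_i,d_k(i))$. Indeed, split the plane into seven equal sectors at $x$. If one sector contained $k+1$ of the centres, all different from $x$, the farthest would be strictly closer to the other $k$ than to $x$. The same argument applies to the particles of one sign.

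The first estimate is deterministic. It bounds the relative velocity that all other particles induce on neighbouring pairs.

**Lemma 4.** *For any graph on the particles with degrees at most $8$,*
$$
\sum_{\text{edges }pq}\frac1{|x_p-x_q|}\Big|\sum_{l\ne p,q}b_l\big(K(x_q-x_l)-K(x_p-x_l)\big)\Big|\le CP.\tag{12}
$$
*Moreover, for every $\varepsilon>0$,*
$$
\sum_{0<|x_i-x_j|\le\varepsilon}\frac1{|x_i-x_j|}\le C(\varepsilon+r)P.\tag{13}
$$

*Proof.* Fix a smooth radial probability density compactly supported in the unit disc. Let $\chi_l$ be its rescaling to $B_l=B(x_l,d_2(l))$. Set
$$\nu=\sum_lb_l\chi_l,\qquad\mathcal E=K*\nu,\qquad P_0=\sum_ld_2(l)^{-2}\le P.$$
By Plancherel's theorem and bounded overlap,
$$\|\nabla\mathcal E\|_2^2=\|\nu\|_2^2\le\Big\|\sum_l\chi_l\Big\|_2^2\le CP_0 .$$

Let $g$ be the centred Hardy–Littlewood maximal function of $|\nabla\mathcal E|$. We claim that, with $d=d_2(p)$,
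$$g(x_p)\le C\inf_{B_p}g+Cd^{-2}.$$
Averages over discs centred at $x_p$ of radius at least $d/8$ are bounded by $C\inf_{B_p}g$. For smaller discs, note that $d_2(p)\le d_2(l)+|x_p-x_l|$. Hence every $B_l$ meeting $B(x_p,d/4)$ has radius at least $3d/8$. By bounded overlap, $|\Delta\nabla\mathcal E|=|\nabla^2\nu|\le Cd^{-4}$ on $B(x_p,d/4)$. The interior estimate for the Laplacian then gives
$$\sup_{B(x_p,d/8)}|\nabla\mathcal E|\le Cd^{-2}\int_{B(x_p,d/4)}|\nabla\mathcal E|+Cd^{-2},$$
which proves the claim.

By Cauchy–Schwarz, bounded overlap and the maximal theorem,
$$\sum_pg(x_p)\le CP_0^{1/2}\|g\|_2+CP_0\le CP_0.$$
We also have the standard pointwise inequality $|\mathcal E(x)-\mathcal E(y)|\le C|x-y|(g(x)+g(y))$; see [13]. Therefore
$$\sum_{\text{edges }pq}\frac{|\mathcal E(x_p)-\mathcal E(x_q)|}{|x_p-x_q|}\le CP_0 .$$
Deleting the terms $l=p,q$ from $\mathcal E$ costs at most $CP_0$ in total, because $K*\chi_l$ has Lipschitz constant $Cd_2(l)^{-2}$.

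It remains to treat $S_l=K(\cdot-x_l)-K*\chi_l$. By Newton's theorem, $S_l$ vanishes outside $B_l$. The bounds $|S_l|\le C|x-x_l|^{-1}$ and $|\nabla S_l|\le C|x-x_l|^{-2}$ imply, for $l\ne p,q$,
$$
\frac{|S_l(x_p)-S_l(x_q)|}{|x_p-x_q|}\le\frac C{|x_p-x_l||x_q-x_l|}\le\frac C{d_1(l)d_2(l)}.
$$
The open disc $B_l$ contains at most one particle besides $l$, so at most eight edges contribute for each $l$. This proves (12).

In (13), the pairs with $|x_i-x_j|<\max(d_2(i),d_2(j))$ contribute at most $2\sum_i1/d_1(i)\le2rP$. For the other pairs, $|x-y|\le3|x_i-x_j|$ on $B_i\times B_j$. By Young's inequality, their contribution is at most
$$3\iint_{|x-y|\le3\varepsilon}\frac{\sum_i\chi_i(x)\sum_j\chi_j(y)}{|x-y|}\,dx\,dy\le C\varepsilon P_0.\qquad∎$$

**Lemma 5.** *If $F\ge0$ and $\sqrt F\in H^1(\mathbb R^{2n})$, then $\int PF\le C\int QF+CI(F)$.*

*Proof.* For $y=(y_1,y_2)\in\mathbb R^2\times\mathbb R^2$,
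$$\operatorname{div}_{y_1}\frac{y_1}{|y_1||y|}=\frac1{|y_1||y|}-\frac{|y_1|}{|y|^3}.$$
Integration by parts and Hardy's inequality in $\mathbb R^4$ give $\int g^2/(|y_1||y|)\le C\int|\nabla g|^2$. By extension and scaling, for $B=B(0,\varrho)\subset\mathbb R^2$,
$$
\int_{B\times B}\frac{g^2}{|y_1||y|}\le C\int_{B\times B}\big(|\nabla g|^2+\varrho^{-2}g^2\big).
$$
Taking $g$ independent of $y_2$ gives the analogous inequality on $B$ with weight $1/(\varrho|y_1|)$.

Fix a particle $l$ and a set $J$ of at most three other labels. Let $\varrho$ be the distance from $x_l$ to the particles outside $J\cup\{l\}$, capped at $r$. Consider the event that all particles of $J$ lie in $B(x_l,\varrho)$, and that either $|J|=3$ or $\varrho=r$. As $J$ varies, these events partition configuration space up to a null set. On each of them $d_4(l)=\varrho$ and, with $y_j=x_j-x_l$,
$$
\frac1{d_1(l)d_2(l)}\le\frac1{\varrho^2}+\sum_{j\in J}\frac1{\varrho|y_j|}+\sum_{j\ne k\in J}\frac{\sqrt2}{|y_j||(y_j,y_k)|}.
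$$
Apply the preceding inequalities to $\sqrt F$ in the variables $(x_j)_{j\in J}$, on which $\varrho$ does not depend. Summing over $J$ and $l$ and using bounded overlap, we get
$$\int PF\le C\int F\sum_ld_4(l)^{-2}+CI(F).$$

If $d_4(l)=r$, then $R_l\le d_4(l)$. Otherwise $\bar B(x_l,d_4(l))$ contains five particles. Three of them have the same sign, so the disc contains a particle $i$ with $R_i\le2d_4(l)$. By bounded overlap, each $i$ is used boundedly many times. Thus $\sum_ld_4(l)^{-2}\le CQ$. ∎

For $n\ge3$ points in the unit square, let $G_n=\sum_i1/(\pi\hat R_i^2)$, where $\hat R_i$ is the uncapped distance to the second nearest neighbour. Put $G_n=0$ for $n\le2$, and define
$$\Theta_k(n)=\max_{0\le c\le k}(2cn-c^2)\le\min(n^2,2kn).$$

**Lemma 6.** *For each $\eta\in(0,1)$ there is $n_0$ with the following property. For every $k>0$ there is $C_{\eta,k}$ such that, for all $n$ and all probability densities $F$ on $([0,1]^2)^n$,*
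$$\int G_nF\ge(1-\eta)\Theta_k(n)-n_0^2-C_{\eta,k}I(F).$$

*Proof.* For independent uniform points, $n\pi\hat R_1^2$ converges in law to the density $ze^{-z}$ on $(0,\infty)$. Under this density $1/z$ has mean $1$. By Fatou's lemma, there is $n_0\ge3$ such that $\int G_n>(1-\eta)n^2$ for all $n\ge n_0$.

The claim is trivial for $n<n_0$. For $n\geq3$, bounded overlap gives $\sum_i\hat R_i^2\le C$, so $G_n\ge c_0n^2$ by Cauchy–Schwarz. This proves the claim for $n\ge\max(3,2k/c_0)$.

For each of the finitely many remaining $n$, choose a bounded truncation of $G_n$ whose integral still exceeds $(1-\eta)n^2$. Poincaré's inequality gives $\|F-1\|_1\le C_nI(F)^{1/2}$. Hence $\int G_nF\ge(1-\eta)n^2-CI(F)^{1/2}$, and the claim follows. ∎

## 4. The Fisher information of close pairs

Choose $r=N^{-1/2}\Gamma^{-1/4}$. Since $D_N$ is bounded, $r\to0$. Put $\mathcal P=\langle\!\langle P\rangle\!\rangle$ and $\mathcal Q=\langle\!\langle Q\rangle\!\rangle$. Both are finite by (7), (11) and Lemma 5.

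Call $i$ *active* if $s_i<r$. In that case let $j(i)$ be its nearest neighbour of the same sign, which is unique almost everywhere, and put $u_i=x_{j(i)}-x_i$. Call an active $i$ *paired* if $j(j(i))=i$. Define
$$
Z_i=\begin{cases}-\Gamma u_i/s_i^2&\text{if $i$ is paired,}\\0&\text{otherwise,}\end{cases}
\qquad\mathcal I'=\Big\langle\!\!\Big\langle\sum_i|\sigma_i-Z_i|^2\Big\rangle\!\!\Big\rangle .
$$
For an isolated pair, $Z$ is the logarithmic gradient of the Gibbs factor $|x_i-x_j|^\Gamma$.

**Proposition 7.** *We have*
$$\mathcal P+\mathcal Q\le CN^2\tag{14}$$
*and*
$$\frac{D_N}N\mathcal I\ \ge\ \frac{D_N}N\mathcal I'+\frac{\mathcal Q}{\pi N^2}-C\Gamma^{1/2}.\tag{15}$$

*Proof.* Set
$$
A=\Big\langle\!\!\Big\langle\sum_{i\text{ paired}}\frac{\sigma_{j(i)}\cdot u_i}{s_i^2}\Big\rangle\!\!\Big\rangle,\qquad B=\Big\langle\!\!\Big\langle\sum_{i\text{ paired}}\frac1{s_i^2}\Big\rangle\!\!\Big\rangle .
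$$
These are finite by (7) and (11), and $\mathcal I'=\mathcal I-2\Gamma A+\Gamma^2B$.

The map $i\mapsto j(i)$ is at most seven-to-one. If $i$ is active but not paired, then $s_i\ge R_{j(i)}$. So, by Cauchy–Schwarz, such indices contribute $O(\sqrt{\mathcal I\mathcal Q})$ to $\langle\!\langle\sum_i(|\sigma_i|+|\sigma_{j(i)}|)/s_i\rangle\!\rangle$.

*Step 1: an integration by parts.* Fix $i\ne j$ of equal sign. Let $\varrho$ be the distance from $x_i$ to the particles of that sign other than $i$ and $j$, capped at $r$. It does not depend on $x_j$. With $u=x_j-x_i$, the event that $i$ is active and $j(i)=j$ is $\{|u|<\varrho\}$. On this event $R_i=\varrho$.

The vector field $u(|u|^{-2}-\varrho^{-2})$ vanishes on $|u|=\varrho$ and has divergence $-2\varrho^{-2}$ away from the origin. Integrate it by parts against $\nabla_{x_j}p_t$ on the disc $|u|<\varrho$. The origin does not contribute: a cutoff at radius $\varepsilon$ costs at most $C\int_{|u|<\varepsilon}p_t|u|^{-2}$, which tends to zero by (7). Summing over $i$ and $j$ gives
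$$
\Big\langle\!\!\Big\langle\sum_{i\text{ active}}\sigma_{j(i)}\cdot u_i\Big(\frac1{s_i^2}-\frac1{R_i^2}\Big)\Big\rangle\!\!\Big\rangle=2\Big\langle\!\!\Big\langle\sum_{i\text{ active}}\frac1{R_i^2}\Big\rangle\!\!\Big\rangle .
$$
Inactive particles contribute at most $CN/r^2=C\Gamma^{1/2}N^2$ to $\mathcal Q$. Since $|u_i|\le R_i$, we conclude that
$$
A\ge2\mathcal Q-C\sqrt{\mathcal I\mathcal Q}-C\Gamma^{1/2}N^2.\tag{16}
$$

*Step 2: the dynamics.* Apply (8) to $W=\sum_i\min\{M,\log(r/s_i)\}$, which cannot increase when particles are removed. Initially $\mathbb P(s_i<s)\le CNs^2$ for $s\le r$, so uniformly in $M$,
$$\mathbb EW(X(0))\le CN\big(1+\log(r\sqrt N)\big)\le CN\log(1/\Gamma).$$
The integrand on the left of (8) is the sum, over active $i$ with $s_i>re^{-M}$, of
$$\frac{u_i}{s_i^2}\cdot\Big(v_{j(i)}-v_i-D_N(\sigma_{j(i)}-\sigma_i)\Big).$$
The applied force cancels. The force between $i$ and $j(i)$ contributes $1/(\pi Ns_i^2)=2D_N\Gamma/s_i^2$. By (12), all other forces contribute at most $CP/N$ in total absolute value. Letting $M\to\infty$ by dominated convergence, we find
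$$
2D_N\Gamma B-2D_NA\le CN\log(1/\Gamma)+C\mathcal P/N+CD_N\sqrt{\mathcal I\mathcal Q}.
$$
Dividing by $2D_N=1/(\pi\Gamma N)$ gives
$$
A-\Gamma B\ge-C\big(\Gamma^{1/2}N^2+\Gamma\mathcal P+\sqrt{\mathcal I\mathcal Q}\big).\tag{17}
$$

*Step 3: conclusion.* Lemma 5 gives $\mathcal P\le C(\mathcal Q+\mathcal I)$. By (11), every error term in (16) and (17) is at most $C\Gamma^{1/2}(\mathcal Q+N^2)$. Therefore
$$
\frac{\mathcal I-\mathcal I'}\Gamma=A+(A-\Gamma B)\ge2\mathcal Q-C\Gamma^{1/2}(\mathcal Q+N^2).
$$
The left side is at most $CN^2$ by (11). Since $\mathcal Q$ is finite and $\Gamma\to0$, this proves (14). Dividing by $2\pi N^2$ then gives (15). ∎

## 5. Passage to the limit

### Compactness

Let $\nu_N^\pm(t)=\mu_N^\pm(t)+a_N([0,t]\times\cdot)$. This empirical measure includes the frozen particles and is continuous in time. For $\varphi\in C_c^\infty(\mathbb R^2)$, the process $\int\varphi\,d\nu_N^\pm$ has drift
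$$
\int(D_N\Delta\varphi\pm f\cdot\nabla\varphi)\,d\mu_N^\pm\pm\iint_{x\ne y}\nabla\varphi(x)\cdot K(x-y)\,d\mu_N^\pm(x)\,d(\mu_N^+-\mu_N^-)(y).
$$
Its martingale part has quadratic variation $O(1/N)$.

Replace $K$ by the bounded continuous kernel $K_\varepsilon=K\min(1,|x|^2/\varepsilon^2)$. The drift is then bounded by a constant $C_\varepsilon$. By (13) and (14), the expected time integral of the absolute error is at most $C(\varepsilon+r)$. Together with (9), this shows that $(\nu_N^+,\nu_N^-,a_N)$ is tight, for uniform convergence in $d_{BL}$ of the first two components and narrow convergence of the third.

Pass to a subsequence that converges in law to $(\nu^+,\nu^-,a)$. By Skorokhod's theorem we may assume almost sure convergence. Put $\mu^\pm(t)=\nu^\pm(t)-a([0,t]\times\cdot)$. By (9), first moments converge in $L^1(\mathbb P)$. Pass to the limit in (10), and then enlarge the finite set of triples. This gives
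$$
\mathbb E\Big[\sum_\pm H(\mu^\pm(T))+2H(a/2)\Big]+\limsup_N\frac{D_N}N\mathcal I\le H_0.\tag{18}
$$
In particular, $a$ and $\mu^\pm(T)$ almost surely have densities. Since $a$ has no atoms in time, $\mu^\pm$ is narrowly continuous and $\mu_N^\pm\to\mu^\pm$ uniformly on $[0,T]$. By the law of large numbers, $\mu^\pm(0)=\rho_0^\pm$.

### The quadratic term

Fix a finite set of pairs $\varphi=(\varphi^+,\varphi^-)$ of continuous functions on $[0,T]\times\mathbb R^2$, with values in $[0,\kappa]$ and supported in a common compact set. Fix $\eta$ and $L$. Cover the spatial supports by $O(\ell^{-2})$ grid squares of side $\ell=\sqrt{L/N}$.

For each time, square and sign, condition on the history, on the labels of that sign in the square, and on all other positions. Apply Lemma 6, rescaled, with $k=\kappa L$. The distance $R_i$ is at most the second-neighbour distance within the square. Writing $n^\pm_\square$ for the particle counts, we obtain
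$$
\frac{\mathcal Q}{\pi N^2}\ge\frac{1-\eta}{N^2\ell^2}\Big\langle\!\!\Big\langle\sum_{\pm,\square}\Theta_k(n^\pm_\square)\Big\rangle\!\!\Big\rangle-\frac{Cn_0^2}{L^2}-C_{\eta,k}\frac{\mathcal I}{N^2}.
$$
In the definition of $\Theta_k$, take $c$ to be $L$ times the value of $\varphi^\pm$ at the centre of the square. The first term on the right is then at least
$$
(1-\eta)\,\mathbb E\max_\varphi\sum_\pm\int_0^T\Big(2\int\varphi^\pm d\mu_N^\pm-\int(\varphi^\pm)^2\Big)dt-o(1).
$$
Let $N\to\infty$, using (11). Then let $L\to\infty$, then $\eta\to0$, and finally enlarge the set of test functions. The result is
$$
\liminf_N\frac{\mathcal Q}{\pi N^2}\ge\mathbb E\iint\big((\mu^+)^2+(\mu^-)^2\big).\tag{19}
$$
By (14), $\mu^\pm\in L^2((0,T)\times\mathbb R^2)$ almost surely.

Now let $N\to\infty$ and then $\varepsilon\to0$ in the formula for the drift, using $\|K-K_\varepsilon\|_1\le C\varepsilon$. With $q=\mu^+-\mu^-$ and $E=f+K*q$, almost surely
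$$
\partial_t\mu^\pm\pm\operatorname{div}(\mu^\pm E)=D\Delta\mu^\pm-a.\tag{20}
$$

### The macroscopic Fisher information

Suppose that $D>0$. We claim that
$$
\liminf_N\frac{\mathcal I'}N\ge\mathbb E\sum_\pm\int_0^TI(\mu^\pm(t))\,dt.\tag{21}
$$
For a pair $\xi=(\xi^+,\xi^-)$ of smooth compactly supported vector fields, put
$$U_\xi(\mu)=\sum_\pm\int(-2\operatorname{div}\xi^\pm-|\xi^\pm|^2)\,d\mu^\pm .$$
The supremum of $U_\xi(\mu)$ over a suitable countable set is $I(\mu^+)+I(\mu^-)$.

Given $\xi_1,\dots,\xi_k$ and $\lambda>0$, let $\omega_m$ be the probability weights proportional to $\exp(\lambda U_{\xi_m}(\mu_N))$. They satisfy
$$\sum_m\omega_mU_{\xi_m}\ge\max_mU_{\xi_m}-\frac{\log k}{\lambda},\qquad\nabla_i\omega_m=O(1/N).$$
Set $Y_i=\sum_m\omega_m\xi_m^{b_i}(x_i)$ and use
$$|\sigma_i-Z_i|^2\ge2(\sigma_i-Z_i)\cdot Y_i-|Y_i|^2.$$
Since $\Gamma N$ is bounded when $D>0$, we have $\langle\!\langle\sum_i|Z_i|\rangle\!\rangle\le\Gamma r\mathcal P=o(N)$. Integrating the term $\sigma_i\cdot Y_i$ by parts and using convexity of the square gives
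$$\frac{\mathcal I'}N\ge\big\langle\!\big\langle\max_mU_{\xi_m}(\mu_N)\big\rangle\!\big\rangle-\frac{T\log k}\lambda-o(1).$$
Letting $N$, $\lambda$ and $k$ tend to infinity, in that order, proves (21).

Combining (15), (18), (19) and (21), we arrive at
$$
\mathbb E\Big[\sum_\pm\Big(H(\mu^\pm(T))+\iint(\mu^\pm)^2+D\int_0^TI(\mu^\pm)\,dt\Big)+\iint\Big(a\log\frac a2-a\Big)\Big]\le H_0.\tag{22}
$$
Here and below, terms multiplied by $D$ are omitted when $D=0$.

**Remark 8.** Lemma 3 and (10) do not use $ND_N\to\infty$. They also hold for $D_N=0$, without the Fisher term, because $F$ is then transported by the flow. So for any bounded sequence $D_N\ge0$, every limit in law of $a_N$ has a density. Even for the deterministic dynamics with independent initial positions, annihilation cannot concentrate on an interface between the two signs.

## 6. Identification of the annihilation rate

We use the DiPerna–Lions commutator lemma [5] in the following form, where the subscript $\varepsilon$ denotes mollification in space. If $w$ and $\nabla V$ belong to $L^2((0,T)\times\mathbb R^2)$, then
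$$\operatorname{div}(w_\varepsilon V)-(\operatorname{div}(wV))_\varepsilon\to0\quad\text{in }L^1.$$

Suppose in addition that $w\in L^\infty_tL^1_x$ is narrowly continuous, that $V\in L^2+L^\infty$, and that
$$\partial_tw+\operatorname{div}(wV)=D\Delta w+g,\qquad g\in L^1.$$
Let $\beta$ be $C^1$ and convex, with $\beta(0)=0$ and bounded derivative. Mollifying the equation and multiplying by $\beta'(w_\varepsilon)$ gives, whenever $w(0)$ and $w(t)$ have densities,
$$
\int\beta(w)\Big|_0^t=\int_0^t\!\!\int\Big[\beta'(w)g-\big(w\beta'(w)-\beta(w)\big)\operatorname{div}V\Big]+\lim_{\varepsilon\to0}D\int_0^t\!\!\int\beta'(w_\varepsilon)\Delta w_\varepsilon.\tag{23}
$$
The last term is nonpositive.

Apply (23) to (20), with $\beta'(z)=\log(\min(z,M)+\delta)$ for $z\ge0$. Since $\beta''(z)\le1/z$ and $I(\mu_\varepsilon)\le I(\mu)$, the last term in (23) is at least $-D\int I(\mu^\pm)\,dt$. The function $z\beta'-\beta$ is $1$-Lipschitz, and $\operatorname{div}V=\pm q$. So the two terms containing $\operatorname{div}V$ add up to at least $-\iint q^2$. Hence
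$$
\sum_\pm\Big(\int\beta(\mu^\pm(T))-\int\beta(\rho_0^\pm)+D\int_0^TI(\mu^\pm)\,dt\Big)+\iint q^2\ge-\iint a\big(\beta'(\mu^+)+\beta'(\mu^-)\big).
$$
The functions $a\log(1+\mu^\pm)\le a\log(1+a)+\mu^\pm$ are integrable by (18). We can therefore let $M\uparrow\infty$ and then $\delta\downarrow0$ by monotone convergence. This gives
$$
\sum_\pm\Big(H(\mu^\pm(T))+D\int_0^TI(\mu^\pm)\,dt\Big)+\iint q^2-H_0\ge-\iint a\log(\mu^+\mu^-).
$$

Insert this into (22) and use $(\mu^+)^2+(\mu^-)^2=q^2+2\mu^+\mu^-$:
$$
\mathbb E\iint\Big(a\log\frac a{2\mu^+\mu^-}-a+2\mu^+\mu^-\Big)\le0.
$$
The integrand is nonnegative and vanishes only where $a=2\mu^+\mu^-$. Thus, almost surely, $a=2\mu^+\mu^-$ and $(\mu^+,\mu^-)$ is a weak solution of (3). In particular, weak solutions exist.

## 7. Uniqueness and conclusion

**Weak solutions are bounded.** Let $M=\max_\pm\|\rho_0^\pm\|_\infty$. In (23), take $\beta$ to be zero on $[0,M]$ and positive beyond $M$. Then $0\le z\beta'-\beta\le z\beta'$, so
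$$-2\rho^+\rho^-\beta'(\rho^+)-\big(\rho^+\beta'(\rho^+)-\beta(\rho^+)\big)(\rho^+-\rho^-)\le0.$$
Hence $\rho^+\le M$, and likewise $\rho^-\le M$. It follows that $E$ is bounded.

**Weak–strong uniqueness.** Suppose that a weak solution $\rho$ satisfies $\nabla\rho^\pm\in L^1_tL^2_x$. Let $\tilde\rho$ be any weak solution with the same data. The difference $w=\tilde\rho-\rho$ satisfies
$$\partial_tw^\pm\pm\operatorname{div}(w^\pm\tilde E)=D\Delta w^\pm+g^\pm,\qquad|g^\pm|\le|\nabla\rho^\pm|\,|\tilde E-E|+C|w|.$$
The Hardy–Littlewood–Sobolev inequality gives $\|\tilde E-E\|_4\le C\|w\|_{4/3}$. Therefore
$$\|g\|_{4/3}\le C(1+\|\nabla\rho\|_2)\|w\|_{4/3}.$$
The derivation of (23) applies with $\beta(z)=|z|^{4/3}$, because $w$ is bounded and $\beta'(w)\in L^\infty_tL^4_x$. It yields
$$\|w(t)\|_{4/3}^{4/3}\le C\int_0^t(1+\|\nabla\rho\|_2)\,\|w\|_{4/3}^{4/3}\,ds.$$
By Gronwall's lemma, $w=0$.

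**Existence of a solution with $\nabla\rho\in L^1_tL^2_x$.** If $D>0$, formula (23) with $\beta(z)=z^2$ on $[0,M]$ shows that every weak solution has $\nabla\rho\in L^2$.

If $D=0$, mollify the Lipschitz data and solve (3) with diffusivity $\epsilon\in(0,1]$. The solution is bounded by $M$, and it is smooth by the usual parabolic bootstrap. It satisfies
$$
\partial_t\rho^\pm\pm E\cdot\nabla\rho^\pm=\epsilon\Delta\rho^\pm-\rho^\pm(\rho^++\rho^-).\tag{24}
$$
Differentiating gives, for $p=2,4$,
$$\frac d{dt}\|\nabla\rho\|_p\le C(1+\|\nabla E\|_\infty)\|\nabla\rho\|_p.$$
For densities bounded in $L^1\cap L^\infty$, the standard logarithmic estimate (cf. [2]) is
$$\|\nabla E\|_\infty\le C\log(e+\|\nabla\rho\|_4).$$
So $\nabla\rho$ is bounded in $L^\infty(0,T;L^2\cap L^4)$, uniformly in $\epsilon$. Since $E$ is uniformly bounded, so are the second moments and $\|\partial_t\rho\|_{H^{-1}}$. As $\epsilon\to0$, a subsequence converges in $C([0,T];L^1)$. The limit is a weak solution with $D=0$ and the same gradient bounds.

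**Proof of Theorem 1.** The preceding steps show that the weak solution is unique. By Sections 5 and 6, every subsequential limit in law of $(\mu_N^+,\mu_N^-,a_N)$ equals the deterministic triple $(\rho^+,\rho^-,2\rho^+\rho^-)$. The whole sequence therefore converges in probability. ∎

**Proof of Corollary 2.** Put $\omega=\min(\rho^+,\rho^-)$. By (3),
$$\partial_tq+\operatorname{div}\big((|q|+2\omega)E\big)=D\Delta q.$$
Suppose that $q$ also solves (2). Then $\operatorname{div}(\omega E)=0$ for almost every $t$. The field $E$ is the gradient of a Lipschitz function. Testing with that function, cut off at infinity, gives $\int\omega|E|^2=0$. Hence $E=0$, and so $q=\operatorname{div}E=0$, almost everywhere on $\{\omega>0\}$.

If $D>0$, the strong maximum principle gives $\rho^\pm>0$ everywhere for $t>0$, so $\iint\rho^+\rho^->0$. Our supposition would then force $q\equiv0$, which contradicts $q(0)\ne0$.

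If $D=0$, equation (24) holds with $\epsilon=0$, so $\rho^\pm\in H^1((0,T)\times\mathbb R^2)$. Under our supposition, $\partial_t\rho^\pm\le0$ almost everywhere on $\{\omega>0\}$. Thus $\partial_t\omega\le0$ almost everywhere. Since $\omega(0)=0$, we get $\rho^+\rho^-\equiv0$. This proves the first assertion.

Finally, let $D=0$, $f=0$ and $m^+=m^-$. Then
$$\frac d{dt}\int|x|^2(\rho^++\rho^-)\le2\int q\,x\cdot E=\frac1{2\pi}\Big(\int q\Big)^2=0.$$
Along characteristics, (24) gives $\rho^\pm\le1/t$. So $\int\rho^\pm(t)\le\pi R^2/t+C/R^2$ for every $R$, and hence $\int\rho^\pm(t)\le Ct^{-1/2}$. Mass is lost only through the reaction term, so $\int_0^T\!\int\rho^+\rho^->0$ for all large $T$. ∎
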